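\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ti}{\mathrm i}
\newcommand{\vt}{\vartheta}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sech}{\operatorname{sech}}

\begin{document}

\title[Eight-vertex model and sinh-Gordon equation]
{The scaling limit of the eight-vertex model and the modified sinh-Gordon equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the massive scaling limit of Baxter's $Q$-function for the ground state of the eight-vertex model, for every crossing parameter in the disordered regime. The Bethe roots and the finite-size energy converge to those of the sine-Gordon vacuum on a circle, as given by the Destri--de Vega equation. The limiting $Q$-function is a connection coefficient for the linear problem of the modified sinh-Gordon equation, which proves the correspondence of Lukyanov and Zamolodchikov for these vacua. At the supersymmetric point, the result reduces to a non-stationary Schr\"odinger equation related to Painlev\'e III.
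\end{abstract}

\maketitle

\section{Introduction}

For one value of its crossing parameter, $\eta=\pi/3$, the eight-vertex model is governed by differential equations. Bazhanov and Mangazeev \cite{bm} discovered that, on a chain of odd length, the ground state solution of Baxter's $TQ$-equation obeys a non-stationary Lam\'e equation. Rosengren \cite{r} proved this as a case of a more general Schr\"odinger equation. In a scaling limit, it leads to the sine-Gordon model and to Painlev\'e III. The paper \cite{bm} ends by asking what survives for other values of $\eta$, and whether the massive sine-Gordon model can be described by partial differential equations. We answer this in the scaling limit, for all $0<\eta<\pi/2$, with proofs that start from the lattice.

To describe the results, consider the periodic XYZ chain
\begin{equation}\label{ham}
\mathcal H=-\frac12\sum_{j=1}^N\left(J_x\sigma_j^x\sigma_{j+1}^x+J_y\sigma_j^y\sigma_{j+1}^y+J_z\sigma_j^z\sigma_{j+1}^z\right).
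\end{equation}
We fix $\gamma=\pi-2\eta$ and approach the critical line as $N\to\infty$, so that
$$J_x+J_y=2,\qquad J_z\to-\cos\gamma,\qquad J_x-J_y\sim 8\sin^2\gamma\left(\frac r{4N}\right)^{2\gamma/\pi}.$$
The limit is expected to be the sine-Gordon model at coupling $\beta^2=16\eta\in(0,8\pi)$, on a circle of length $r$ in units of the inverse soliton mass. We prove that the ground state energy is
$$E_N=Ne_\infty-\frac{r\sin\gamma}{\gamma N}\int_{-\infty}^\infty\sinh t\,\im\log\big(1+e^{2\pi\ti Z(t)}\big)\,dt+o\left(\frac1N\right),$$
see Theorem \ref{slt}. Here $e_\infty$ is the energy per site of the infinite chain with the same couplings, and $Z$ solves the Destri--de Vega equation
\begin{equation}\label{ddv}
2\pi Z(t)=r\sinh t+2\pi k+2\int_{-\infty}^\infty G(t-t')\im\log\big(1+e^{2\pi\ti Z(t')}\big)\,dt',
\end{equation}
with $G$ as in \eqref{ker}, $k=0$ for even $N$ and $k=1/4$ for odd $N$. Each Bethe root converges, and so does the $Q$-function once its bulk factor is removed.

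The differential equation that replaces Painlev\'e III for general $\eta$ is the modified sinh-Gordon equation
\begin{equation}\label{shg}
\partial\bar\partial\phi=e^{2\phi}-|P|^2e^{-2\phi},\qquad P(w)=m^2e^{\xi w}(1+e^w),\qquad \xi=\frac{2\eta}\gamma.
\end{equation}
We show that the limiting $Q$-function is a connection coefficient for its linear problem, see Theorem \ref{odt} and Corollary \ref{mc}. In \S\ref{sus}, we deduce the non-stationary Mathieu equation of \cite{bm}.

Both results have been predicted in the physics literature. The link between the XYZ chain and the sine-Gordon model goes back to Luther \cite{l}. Equations of the type \eqref{ddv} are due to Kl\"umper, Batchelor and Pearce \cite{kbp} and to Destri and de Vega \cite{dv}. The closest precursor of Theorem \ref{slt} is the work of Fioravanti and Rossi \cite{fr}, who derive such an equation for the XYZ chain from an assumed pattern of Bethe roots and pass formally to the same limit. The relation between \eqref{ddv} and \eqref{shg} was found by Lukyanov and Zamolodchikov \cite{lz}, as a massive version of the ODE/IM correspondence \cite{dt,blz}. The linear problem, the connection coefficients and their functional relations in \S\ref{shs} all come from \cite{lz}. The derivation there is restricted to $\xi\le1$, which excludes the supersymmetric point $\xi=2$. It also assumes uniqueness of the classical solution and continuity of the zeros in the mass parameter.

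The rigorous results known to us mostly concern critical or free models. For the six-vertex model, condensation of Bethe roots is proved in \cite{k,dkkmt} and, in a range of anisotropies, convergence to the free field in \cite{dklm}. For the sine-Gordon model at the free fermion point $\beta^2=4\pi$ and its relation to near-critical dimers, see \cite{bw,bmr}.

The main obstacle to a proof for all couplings is that, for $\xi>1$, the function $Z$ is not obviously monotone, so its half-integer points need not be the Bethe roots. We show by an inequality of Schwarz--Pick type that it crosses each half-integer transversally, see Lemma \ref{trl}. This makes it possible to argue by continuation in the parameters, as Yang and Yang \cite{yy} did for the XXZ chain, both on the lattice and for \eqref{shg}. The two sides are then identified by a uniqueness theorem, Proposition \ref{unp}. We treat only the ground state, and we do not construct the field theory or its correlation functions.

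\section{Preliminaries}

Throughout, $0<\eta<\pi/2$, $q=e^{-\ell}\in(0,1)$, $N\ge2$ and
$$\gamma=\pi-2\eta,\quad \xi=\frac{2\eta}\gamma,\quad h=\frac{\pi^2}{\gamma}=\pi(1+\xi),\quad L=\frac{\pi\ell}\gamma,\quad N_0=\left\lfloor\frac N2\right\rfloor.$$
We write $\vt_j(u)$ for the theta functions of nome $q^2$ in the notation of \cite{ww}, and
$$[u]=\vt_4(0)\vt_1(u)\vt_4(u),\qquad \zeta(u)=\vt_1(u)/\vt_4(u).$$
The eight-vertex $R$-matrix is
$$R(u)=\begin{pmatrix}a&0&0&d\\0&b&c&0\\0&c&b&0\\d&0&0&a\end{pmatrix},\qquad
\begin{aligned}
a&=\vt_4(2\eta)\vt_4(u-\eta)\vt_1(u+\eta),\\
b&=\vt_4(2\eta)\vt_1(u-\eta)\vt_4(u+\eta),\\
c&=\vt_1(2\eta)\vt_4(u-\eta)\vt_4(u+\eta),\\
d&=\vt_1(2\eta)\vt_1(u-\eta)\vt_1(u+\eta).
\end{aligned}$$
The transfer matrices $T(u)=\operatorname{tr}_0R_{0N}(u)\dotsm R_{01}(u)$ commute \cite[Ch.\ 10]{b}. Since $R(\eta)$ is $[2\eta]$ times the permutation operator,
\begin{equation}\label{ht}
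\mathcal H=NC-\frac{\zeta(2\eta)}{\zeta'(0)}\,T(\eta)^{-1}T'(\eta),
\end{equation}
where $C$ is a scalar independent of $N$ and the couplings in \eqref{ham} are
$$J_x=1+\zeta(2\eta)^2,\qquad J_y=1-\zeta(2\eta)^2,\qquad J_z=\zeta'(2\eta)/\zeta'(0).$$

The operators $\mathcal H$ and $T(u)$ commute with spin reversal and preserve the parity of the number of up spins. As $J_x>|J_y|$, the Perron--Frobenius theorem shows that the lowest eigenvalue of $\mathcal H$ in each parity sector is simple, with a positive eigenvector. Let $\Psi$ be this eigenvector, of norm one, in the sector with the parity of $N_0$, and let $E_N$ be its eigenvalue. Then $T(u)^t\Psi=\Lambda(u)\Psi$ for an entire function $\Lambda$.

The number $E_N$ is the lowest eigenvalue of $\mathcal H$ on the whole space. For odd $N$ this is clear, since spin reversal exchanges the sectors. For even $N$, all ground states are fixed by $\prod_j\sigma_j^x$. If $\kappa\in(0,1)$ is the elliptic modulus, then $0<\zeta(2\eta)^2\le\kappa$ and $J_z^2=(1-\zeta(2\eta)^2/\kappa)(1-\kappa\zeta(2\eta)^2)$, so $J_y>|J_z|$. Permuting the axes, we see that ground states are also fixed by $\prod_j\sigma^y_j$. Hence $\prod_j\sigma_j^z=(-1)^{N/2}$ on them, as claimed.

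We define the $Q$-function by the bilinear pairing
$$Q(u)=\langle\Psi,g(u)^{\otimes N}\rangle,\qquad g(u)=\begin{pmatrix}\vt_2(u)\\ \vt_3(u)\end{pmatrix}.$$
It is an even theta function of order $N$ for the lattice $\pi\mathbb Z+2\ti\ell\mathbb Z$, real on the real axis and positive on the imaginary axis, with $Q(u+\pi)=(-1)^{N_0}Q(u)$. Its zeros are the Bethe roots. The next lemma is an instance of Baxter's pair propagation argument \cite[\S 10.5]{b}; we include a proof that covers odd $N$.

\begin{lemma}
We have
\begin{equation}\label{tq}
\Lambda(u)Q(u)=[u+\eta]^NQ(u-2\eta)+[u-\eta]^NQ(u+2\eta).
\end{equation}
\end{lemma}

\begin{proof}
We claim that
$$R(u)\,g(\eta)\otimes g(u)=[u+\eta]\,g(\eta)\otimes g(u-2\eta).$$
Both sides are multiplied by $1\otimes\sigma^z$ under $u\mapsto u+\pi$, and by $-q^{-3/2}e^{-3\ti u}\,1\otimes\sigma^x$ under $u\mapsto u+\ti\ell$. Their components are thus theta functions of order three. They agree at $u=\eta$, and at $u=-\eta$, where $R$ annihilates symmetric tensors. Hence they also agree at $\pm\eta+\ti\ell$, which proves the claim.

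Write $R=(R_{ij})$ as a matrix of operators on the second factor, using a basis of the first factor that starts with $g(\eta)$. Then $R_{21}(u)g(u)=0$ and $R_{11}(u)g(u)=[u+\eta]g(u-2\eta)$. Both $R(u)-R(-u)$ and $R_{11}(u)+R_{22}(u)$ equal the scalar $a+b$. Thus $R_{22}(u)=-R_{11}(-u)$, and $R_{22}(u)g(u)=[u-\eta]g(u+2\eta)$. It follows that $T(u)g(u)^{\otimes N}$ is the trace of a product of triangular matrices, and pairing it with $\Psi$ gives \eqref{tq}.
\end{proof}

The bulk behaviour of $Q$ is described by
$$B(u)=-\frac{u^2}{2\ell}-\sum_{j=1}^\infty\frac{\cosh(2\pi ju/\ell)}{2j\sinh(\pi^2j/\ell)\cosh(\pi\gamma j/\ell)},\qquad |\re u|<\frac{\pi+\gamma}2.$$
Since $[u]$ is a positive multiple of $\vt_1$ with nome $q$, the imaginary transformation and the product formula give
\begin{equation}\label{bb}
B(u)+B(u-\gamma)=\log[u+\eta]+\text{real constant}.
\end{equation}
We introduce the rapidity $\theta$ and the reduced $Q$-function by
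$$u=u(\theta)=\frac{\ti\gamma}\pi\left(\theta+\frac L2\right),\qquad D_N(\theta)=Q(u)e^{-NB(u)}.$$
The strip $|\re u|<\pi/2$ becomes
$$\Sigma=\{\theta:|\im\theta|<h/2\},$$
with $\re u=\pi/2$ as its lower edge. Since $g(u+\ti\ell)=e^{\ell/2-\ti u}\sigma^xg(u)$, the function $D_N(\theta+L)$ is obtained from $D_N(\theta)$ by reversing all spins in $\Psi$. In particular, $D_N$ has period $2L$.

We now formulate \eqref{ddv} precisely. Define even Schwartz functions $S$, $K$, $G$ by their Fourier transforms $\hat S(\nu)=\int e^{\ti\nu t}S(t)\,dt$ etc., namely,
\begin{equation}\label{ker}
\hat S=\frac1{2\cosh\frac{\pi\nu}2},\qquad
\hat K=\frac{\sinh\frac{\pi(\xi-1)\nu}2}{\sinh\frac{h\nu}2},\qquad
\hat G=\frac{\hat K}{1+\hat K}=\hat S\,\frac{\sinh\frac{\pi(\xi-1)\nu}2}{\sinh\frac{\pi\xi\nu}2}.
\end{equation}
Thus $S(t)=\sech (t)/2\pi$. For $|\alpha|<\beta$, the quotient $\sinh\alpha\nu/\sinh\beta\nu$ is the transform of
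\begin{equation}\label{pk}
\frac1{2\beta}\,\frac{\sin(\pi\alpha/\beta)}{\cosh(\pi t/\beta)+\cos(\pi\alpha/\beta)},
\end{equation}
which has the sign of $\alpha$. Let $U$ be a bounded harmonic function on $\Sigma$, odd in $\im\theta$, and write $U_y(t)=U(t-\ti h/2+\ti y)$, so that $U_0$ is the boundary value. Poisson's formula for a strip gives
\begin{equation}\label{poi}
U_\pi=K*U_0,\qquad U_{\pi/2}=S*(U_0+U_\pi).
\end{equation}

Given a smooth real function $Z_0$, called the \emph{source}, we define a \emph{vacuum} to be a non-decreasing function $n:\mathbb R\to\mathbb Z$ such that $Z_0-n$ is bounded and
\begin{equation}\label{vac}
Z=Z_0+K*(Z_0-n)\qquad\text{satisfies}\qquad |Z-n|\le\frac12.
\end{equation}
Values at jumps are disregarded. Since $Z$ is continuous, each jump goes from some $j$ to $j+1$, at a point $t_j$ where $Z(t_j)=j+1/2$. We always write $s=Z-n$. As $G+G*K=K$,
\begin{equation}\label{gs}
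Z=Z_0+G*s.
\end{equation}
Hence $Z_0-n$, $Z-Z_0$ and each derivative of $Z-Z_0$ have bounds depending only on $\xi$. We need the two sources
\begin{align}
\label{cs}Z_0(t)&=k+\frac r{2\pi}\sinh t,&& r>0,\\
\label{ls}Z_0(t)&=k+N\int_0^t\sum_{j\in\mathbb Z}S\big(t'-(j+\tfrac12)L\big)\,dt',&& k=\frac N4-\frac{N_0}2.
\end{align}
Away from half-integer values of $Z$, we have $\pi s=\im\log(1+e^{2\pi\ti Z})$, so for the first source \eqref{gs} is the equation \eqref{ddv}.

The \emph{$Q$-function of a vacuum} is the zero-free holomorphic function $D$ on $\Sigma$, positive on $\mathbb R$ with $D(0)=1$, whose argument $U$ is bounded and satisfies $U_0=\pi(Z_0-n)$.

Conversely, let $D$ be holomorphic near $\overline\Sigma$. We call it \emph{adapted} to $Z_0$ if it is zero-free in $\Sigma$, positive on $\mathbb R$, has bounded argument $U$, and $e^{-\pi\ti Z_0(t)}D(t-\ti h/2)$ is real for real $t$. Then $n=Z_0-U_0/\pi$ is integer-valued, and it jumps upwards at each zero of $D(t-\ti h/2)$ by the multiplicity. Defining $Z$ as in \eqref{vac}, we have
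\begin{equation}\label{zu}
\pi Z=\pi Z_0+U_\pi,\qquad \pi s=U_0+U_\pi.
\end{equation}
So $n$ is a vacuum exactly when $|U_0+U_\pi|\le\pi/2$, and its $Q$-function is then $D/D(0)$.

\section{Scaling limit}

\subsection{The Destri--de Vega equation}

Our first main result is the following. We write $e_\infty=e_\infty(\eta,q)$ for the limit of $E_N/N$ at fixed $\eta$ and $q$.

\begin{theorem}\label{slt}
Fix $0<\eta<\pi/2$ and $r>0$. Let $N\to\infty$ through even integers, with $k=0$, or through odd integers, with $k=1/4$, and let $q$ vary so that
\begin{equation}\label{sc}
4Nq^{\pi/2\gamma}\to r.
\end{equation}
The source \eqref{cs} has a unique vacuum. With $t_j$, $s$ and $D$ referring to this vacuum, the following holds.
\begin{enumerate}
\item The zeros of $Q$ are simple. Modulo $\pi$, they are $\pi/2+u(t_j^{(N)})$, $j\in\mathbb Z$, where $t_j^{(N)}$ is real and increasing in $j$, and $t_j^{(N)}\to t_j$ for each $j$.
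\item $D_N(\theta)/D_N(0)\to D(\theta)$, locally uniformly in $\Sigma$.
\item The ground state energy satisfies
\begin{equation}\label{el}
N(E_N-Ne_\infty)\to-\frac{\pi r\sin\gamma}\gamma\int_{-\infty}^\infty s(t)\sinh t\,dt.
\end{equation}
\end{enumerate}
\end{theorem}

The integral in \eqref{el} is oscillatory. It is defined by inserting a factor $\chi(|t|-M)$ and letting $M\to\infty$, where $\chi$ is smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. The existence of this limit is part of the theorem.

We begin with three facts about vacua. For $\xi<1$, the first one uses monotonicity in the spirit of Avila's treatment of the conformal case \cite{a}.

\begin{proposition}\label{unp}
For all $\xi>0$, $r>0$ and real $k$, the source \eqref{cs} has at most one vacuum.
\end{proposition}

\begin{proof}
Let $n$ and $\tilde n$ be vacua. If $\xi=1$, then $K=0$ and $Z=Z_0$ determines $n$.

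Let $\xi<1$. By \eqref{pk}, $K$ is negative and $O(e^{-2|t|/(1+\xi)})$. As $\hat K(\pm\ti)=-1$, we have $K*\sinh=-\sinh$, so
\begin{equation}\label{att}
Z=k(1+\hat K(0))+|K|*n.
\end{equation}
Since $Z_0(t_j)-j$ and $Z_0(\tilde t_j)-j$ are bounded, $\tilde t_j-t_j\to0$ as $j\to\pm\infty$. If $n\ne\tilde n$, we may therefore assume that $\tilde t_j-t_j$ has a positive maximum $\delta$, attained at $j=i$. Then $\tilde n(t+\delta)\ge n(t)$, with strict inequality on some interval. By \eqref{att}, $\tilde Z(\tilde t_i)>Z(t_i)$. This is impossible, as both equal $i+1/2$.

Let $\xi>1$ and put $f=n-\tilde n$, which is bounded and integer-valued. We have $Z-\tilde Z=-K*f$ and $|Z-\tilde Z-f|\le1$, so $f\cdot(K*f)\le0$ pointwise. With $\lambda=\pi/h$, we integrate this inequality against $\sech2\lambda t$ and symmetrize, using
$$\sech2\lambda t+\sech2\lambda t'=\frac{2\cosh\lambda(t+t')\cosh\lambda(t-t')}{\cosh2\lambda t\,\cosh2\lambda t'}.$$
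In terms of $f_\pm(t)=e^{\pm\lambda t}f(t)\sech2\lambda t\in L^1\cap L^2$, the result is
$$\sum_\pm\iint f_\pm(t)f_\pm(t')K(t-t')\cosh\lambda(t-t')\,dt\,dt'\le0.$$
The function $K(t)\cosh\lambda t$ is integrable, with Fourier transform
$$\re\hat K(\nu+\ti\lambda)=\cos\gamma\,\frac{\cosh(\pi(\xi-1)\nu/2)}{\cosh(h\nu/2)}.$$
This is positive since $\gamma<\pi/2$. Hence $f=0$.
\end{proof}

\begin{lemma}\label{stl}
Fix $\xi$. Suppose that a sequence of sources, each having a vacuum, converges locally uniformly to \eqref{cs}. Then \eqref{cs} has a vacuum. The points $t_j$ converge to those of this vacuum, the functions $s$ converge almost everywhere, and the $Q$-functions converge locally uniformly in $\Sigma$.
\end{lemma}

\begin{proof}
The functions $n$ are monotone and $Z_0-n$ is uniformly bounded. By Helly's theorem, every subsequence has a pointwise convergent subsequence. By dominated convergence in \eqref{vac}, its limit is a vacuum for \eqref{cs}. By Proposition \ref{unp}, the whole sequence converges away from the jumps of this vacuum. This gives the claims for $t_j$ and $s$. The Poisson integrals $\arg D$ then converge locally uniformly, and so does $\log D$, since $D(0)=1$.
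\end{proof}

\begin{lemma}\label{trl}
Let $n$ be a vacuum for \eqref{ls} or for \eqref{cs}. In the second case, assume that $|k|\le1/4$ or $\xi\le1$. Then $Z'(t)>0$ whenever $Z(t)\in\mathbb Z+1/2$. In particular, $t_j$ is the only solution of $Z(t)=j+1/2$.
\end{lemma}

\begin{proof}
For $\xi=1$, we have $Z'=Z_0'>0$. For $\xi<1$, write $Z=(Z_0+K*Z_0)+|K|*n$. The last term has positive derivative. The first is constant for \eqref{cs}. It is increasing for \eqref{ls}, since $S+K*S$ has transform $\sinh(\pi\xi\nu/2)/\sinh(h\nu/2)$ and is thus positive.

Let $\xi>1$. By \eqref{ker} and \eqref{pk}, $G$ is the convolution of $S$ with a positive function of integral $1-1/\xi$. By \eqref{gs},
$$W=2\pi(Z-Z_0)=\sech*f$$
for some $f$ with $|f|\le1/2$. Thus $|W|\le\pi/2$. For any $|\beta|\le\pi/2$, the substitution $\tanh t=\sin\psi$ gives
\begin{align*}
W\sin\beta-W'&\le\frac12\int_{-\infty}^\infty|\sin\beta+\tanh t|\sech t\,dt\\
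&=\frac12\int_{-\pi/2}^{\pi/2}|\sin\beta+\sin\psi|\,d\psi=\beta\sin\beta+\cos\beta.
\end{align*}
Choosing $\beta$ as the value of $W$ at a given point, we obtain $W'\ge-\cos W$. Where $Z\in\mathbb Z+1/2$, we have $-\cos W=\cos2\pi Z_0$. It is therefore enough to prove that
\begin{equation}\label{si}
2\pi Z_0'>-\cos2\pi Z_0.
\end{equation}
For \eqref{cs} with $|k|\le1/4$, this is clear from $-\cos(2\pi k+r\sinh t)\le r|\sinh t|$.

For \eqref{ls}, write $2\pi(Z_0-k)=NA$. Then $A$ is odd and increasing, with $A(t+L)=A(t)+\pi$, $A(L/2)=\pi/2$ and $A'(t)>\sech(t-L/2)$. For $0\le t\le L/2$ it follows that
$$0\le A(t)\le\int_{-\infty}^{t-L/2}\sech t'\,dt'=\arcsin\sech(t-L/2).$$
Thus $|\sin A|<A'$ on this interval, and by symmetry everywhere. If $N$ is odd, then $-\cos2\pi Z_0=\sin NA\le N|\sin A|$. If $N$ is even, then $-\cos2\pi Z_0=-\cos NA\le2|\sin(NA/2)|\le N|\sin A|$. This proves \eqref{si}.
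\end{proof}

\subsection{The Bethe roots}

The next result locates the Bethe roots on every finite chain.

\begin{proposition}\label{brp}
For all $N$, $\eta$ and $q$, the function $D_N$ is adapted to the source \eqref{ls}, and the corresponding function $n$ is a vacuum.
\end{proposition}

\begin{proof}
Let $u=u(t-\ti h/2)$ with $t$ real, so that $\bar u=\pi-u$. By Poisson summation,
\begin{equation}\label{ib}
-N\im B(u)=\pi Z_0(t)+\frac{\pi N_0}2.
\end{equation}
Thus $e^{-\pi\ti Z_0(t)}D_N(t-\ti h/2)$ is a positive multiple of $\ti^{N_0}Q(u)$, which is real. As $D_N$ is periodic, it is adapted as soon as it has no zeros in $\Sigma$. In that case, \eqref{bb}, \eqref{zu} and \eqref{ib} give
$$\pi Z(t)=\arg\frac{Q(u-\gamma)}{[u+\eta]^N}-\frac{\pi N_0}2.$$
Since $\overline{[u+\eta]}=[u-\eta]$, $\overline{Q(u-\gamma)}=Q(u-2\eta)$ and $Q(u+2\eta)=(-1)^{N_0}Q(u-\gamma)$, this implies
$$e^{2\pi\ti Z(t)}=\frac{[u-\eta]^NQ(u+2\eta)}{[u+\eta]^NQ(u-2\eta)}.$$
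By \eqref{tq}, $Z\in\mathbb Z+1/2$ at every jump of $n$. Note also that $Z(t+2L)=Z(t)+N$, and that $s$ is odd about $-L/2$, since $Qe^{-NB}$ is real for real arguments.

Fix $N$, and let $\mathcal S$ be the set of $(\eta,q)$ for which the proposition holds. The vector $\Psi$ depends continuously on $(\eta,q)$. By Hurwitz's theorem, $\mathcal S$ is closed in $(0,\pi/2)\times(0,1)$.

We show that $\mathcal S$ is open. At a point of $\mathcal S$, the zeros of $Q$ are simple and lie on $\re u\in\pi/2+\pi\mathbb Z$. As the zero set is always invariant under $u\mapsto\pi-\bar u$, this persists at nearby points, and the jumps $t_j$ move continuously. The equations $Z(t_j)=j+1/2$ persist, since $Z(t_j)$ is a half-integer. By \eqref{zu}, $Z$ and $Z'$ vary continuously, so by periodicity the conclusion of Lemma \ref{trl} persists as well. Hence $Z$ crosses $j+1/2$ only at $t_j$, and upwards, which gives $|Z-n|\le1/2$.

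It remains to find one point of $\mathcal S$. Take $\eta=\pi/4$ and let $q\to1$. Then $\mathcal H\to-\sum_j\sigma_j^x\sigma_{j+1}^x$, so all components of $\Psi$ in its sector have the same limit. We can write $Q=\Pi(\vt_2,\vt_3)$, where the form $\Pi(x,y)$ has real coefficients, is even or odd in $x$, and tends to a multiple of $(y+x)^N+(-1)^{N_0}(y-x)^N$. The limit has $N$ distinct zeros $x/y$ on $\ti\mathbb R\cup\{\infty\}$. By reflection symmetry, so does $\Pi$ for $q$ near $1$. As $u$ runs through a period of the line $\re u=\pi/2$, the quotient $\vt_2/\vt_3$ takes every value in $\ti\mathbb R\cup\{\infty\}$. This accounts for all $N$ zeros of $Q$, which are thus simple and on the line. Since $K=0$, the function $Z=Z_0$ has exactly $N$ half-integer points per period, so all of them are jumps of $n$. Hence $n-\lfloor Z+1/2\rfloor$ is constant, and it vanishes because $s$ is odd about $-L/2$.
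\end{proof}

The condition \eqref{sc} says that $4Ne^{-L/2}\to r$. Then \eqref{ls} converges to \eqref{cs} locally uniformly, with all derivatives. Thus Propositions \ref{unp} and \ref{brp} and Lemma \ref{stl} prove all of Theorem \ref{slt} except part (3).

\subsection{The energy}

\begin{lemma}\label{enl}
For all $N$, $\eta$ and $q$, with $Z_0$ and $s$ as in Proposition \ref{brp},
$$E_N-Ne_\infty=-\frac{2h}N\,\frac{\zeta(2\eta)}{\zeta'(0)}\int_{-L/2}^{L/2}Z_0''(t)s(t)\,dt.$$
\end{lemma}

\begin{proof}
Since $N\ge2$, the last term of \eqref{tq} has a multiple zero at $u=\eta$. As $Q$ is even, \eqref{ht} gives
$$E_N=Ne+2\,\frac{\zeta(2\eta)}{\zeta'(0)}\,\frac d{du}\log D_N\Big|_{u=\eta},$$
with $e$ independent of $N$. The point $u=\eta$ is $\theta=-L/2-\ti h/2+\ti\pi/2$. By the Cauchy--Riemann equations, \eqref{poi} and \eqref{zu}, the derivative equals
$$\frac\pi\gamma\,U_{\pi/2}'(-L/2)=h\,(S'*s)(-L/2).$$
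This is bounded in $N$, so $e=e_\infty$. The same computation applies to the spin-reversed vector, so $(S'*s)(L/2)$ has the same value. Since $s$ has period $2L$, the sum of the two values is $-N^{-1}\int_{-3L/2}^{L/2}Z_0''s\,dt$. The lemma follows, as $Z_0''s$ is even about $-L/2$.
\end{proof}

In the limit \eqref{sc}, $\zeta(2\eta)/\zeta'(0)\to\sin\gamma$. For fixed $M$, the integral of $\chi(|t|-M)Z_0''s$ converges by Lemma \ref{stl}. To prove \eqref{el}, we must bound the remaining part uniformly in $N$. We treat $t>0$; the case $t<0$ is identical.

On $[0,L/2]$, the function $Z_0'$ lies between two positive constant multiples of $e^t$, and all higher derivatives are $O(e^t)$. By the remark after \eqref{gs}, the same holds for $Z$ on $[M,L/2]$ when $M$ is large. Almost everywhere, $s=b_1(Z)$, where $b_1$ has period $1$ and $b_1(x)=x$ for $|x|<1/2$. Choose periodic functions with $b_3'=b_2$ and $b_2'=b_1$, and let $f=(1-\chi(t-M))Z_0''/Z'$. Then $f$, $f'$ and $f''$ are uniformly bounded, and $f(M)=f(L/2)=0$. Integrating by parts twice,
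$$\int_M^{L/2}fZ'b_1(Z)\,dt=-\left[\frac{f'}{Z'}\,b_3(Z)\right]_M^{L/2}+\int_M^{L/2}\left(\frac{f'}{Z'}\right)'b_3(Z)\,dt=O(e^{-M}).$$
The same estimate, for the source \eqref{cs} and the difference of two cutoffs, shows that the integral in \eqref{el} exists and is independent of $\chi$. This completes the proof of Theorem \ref{slt}.

\section{Modified sinh-Gordon equation}\label{shs}

\subsection{The linear problem}

Let $w=x+\ti y$, $m>0$, $0<k<1/2$ and
$$\mu=1-4k,\qquad r=4m\int_{-\infty}^0e^{\xi x/2}\sqrt{1-e^x}\,dx=4m\,\frac{\Gamma(\xi/2)\Gamma(3/2)}{\Gamma((\xi+3)/2)}.$$
Let $\phi$ be the smooth real solution of \eqref{shg} on $\mathbb C$, of period $2\pi\ti$, such that
\begin{equation}\label{bc}
\phi=2k\xi x+O(1)\quad(x\le0),\qquad \phi=\frac{(1+\xi)x}2+O(1)\quad(x\ge0).
\end{equation}
The equation \eqref{shg} is the compatibility condition for
\begin{equation}\label{lin}
\partial F=\begin{pmatrix}-\frac12\partial\phi&e^{\theta+\phi}\\ Pe^{\theta-\phi}&\frac12\partial\phi\end{pmatrix}F,\qquad
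\bar\partial F=\begin{pmatrix}\frac12\bar\partial\phi&\bar Pe^{-\theta-\phi}\\ e^{-\theta+\phi}&-\frac12\bar\partial\phi\end{pmatrix}F.
\end{equation}
Up to a shift of $\theta$, this is the system of \cite{lz}, where $\alpha=1/\xi$, $l=2k-1/2$ and $(z/s)^{2\alpha}=-e^w$.

Cut the plane along the horizontal half-lines to the left of the zeros of $P$, and take $\arg P=0$ on the real axis. We use the flat coordinate $\omega=\int_{-\infty}^w\sqrt P\,dw$ and the functions
$$v=\phi-\tfrac12\log|P|,\qquad \tilde F=e^{\ti\sigma^z(\arg P)/4}F.$$
They satisfy \eqref{shg} and \eqref{lin} with $(w,\phi,P,F)$ replaced by $(\omega,v,1,\tilde F)$. As $x\to\infty$, $\omega\sim2me^{(1+\xi)w/2}/(1+\xi)$, so $\omega$ is a coordinate near infinity in sectors of arbitrary opening. On the upper side of the strip $|y|<\pi$,
\begin{equation}\label{om}
e^{-\ti\pi\xi/2}\omega\in(0,r/4]\quad(x\le0),\qquad e^{-\ti\pi\xi/2}\omega\in r/4+\ti[0,\infty)\quad(x\ge0),
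\end{equation}
with $|\omega|$ increasing. By the argument principle, $\log\omega$ maps this strip conformally onto a domain that contains all points with $|\arg\omega|<\pi\xi/2$.

Put $\Omega=e^\theta\omega+e^{-\theta}\bar\omega$ and $\mathbf e_\pm=(1,\pm1)^t$. Let $F(w,\theta)$ be the solution of \eqref{lin} with
\begin{equation}\label{jo}
e^\Omega\tilde F\to\mathbf e_-\qquad\text{as}\quad\omega\to\infty,\quad|\arg\omega+\im\theta|\le\frac\pi2.
\end{equation}
The \emph{connection coefficients} $D_\pm$ are defined by
\begin{equation}\label{cc}
\lim_{x\to-\infty}F(x+\ti y,\theta)=e^{(\mu\theta/2-\ti k\xi y)\sigma^z}\begin{pmatrix}D_-(\theta)\\-D_+(\theta)\end{pmatrix}.
\end{equation}
Lemmas \ref{pdl} and \ref{jol} below show that $\phi$, $F$ and $D_\pm$ are well defined. Our second main result is the following.

\begin{theorem}\label{odt}
For all $\xi>0$, $m>0$ and $0<k<1/2$, the entire functions $D_\pm$ have no zeros in $\Sigma$. If $k\le1/4$ or $\xi\le1$, the source \eqref{cs} has a unique vacuum. Its jumps are the real zeros of $D_+(t-\ti h/2)$, and its $Q$-function is $D_+(\theta)/D_+(0)$.
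\end{theorem}

Together with Theorem \ref{slt} and Lemma \ref{stl}, this gives the description of the eight-vertex model announced in the introduction. As in \cite{lz}, the value $k=0$ is reached as a limit.

\begin{corollary}\label{mc}
For every $0<\eta<\pi/2$ and $r>0$, we have in the limit \eqref{sc}
$$\frac{D_N(\theta)}{D_N(0)}\to\frac{D_+(\theta)}{D_+(0)}\bigg|_{k=1/4}\quad(N\text{ odd}),\qquad
\frac{D_N(\theta)}{D_N(0)}\to\lim_{k\to0}\frac{D_+(\theta)}{D_+(0)}\quad(N\text{ even}),$$
locally uniformly in $\Sigma$.
\end{corollary}

In the proof of Theorem \ref{odt}, $\xi$ is fixed and $c$, $C$ denote positive constants. Unless otherwise stated, estimates are locally uniform in $(k,m)$.

\begin{lemma}\label{pdl}
The solution $\phi$ exists and is unique. It is even in $y$ and depends continuously on $(k,m)$ in $C^1_{\mathrm{loc}}$. There is a constant $\phi_0$ such that
\begin{equation}\label{ap}
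\phi-2k\xi x-\phi_0\quad\text{and its gradient are}\quad O(e^{cx}),\qquad x\to-\infty.
\end{equation}
At the centre of any disc of radius $R\ge3$ in a flat coordinate,
\begin{equation}\label{dec}
|v|+|\nabla_\omega v|\le Ce^{-R},
\end{equation}
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Choose a smooth periodic function $\phi_*$ that equals $\frac12\log|P|$ for $x\ge1$, equals $2k\xi x+e^{4k\xi x}-e^{(2-4k)\xi x}$ for $x\le-1$, and has positive Laplacian at the zeros of $P$. Then
$$\partial\bar\partial\phi_*=A_1e^{2\phi_*}-A_2|P|^2e^{-2\phi_*},$$
with functions $A_1$, $A_2$ lying between two positive constants. (For $|x|\le1$, take $A_2$ to be a large constant and solve for $A_1$.) Thus $\phi_*+C$ is a supersolution and $\phi_*-C$ a subsolution for large $C$. Solving Dirichlet problems on long cylinders and using interior estimates \cite{gt}, we obtain a solution between them.

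If $f$ is the difference of two solutions, then $f$ is bounded and $f\Delta f>0$ wherever $f\ne0$. So $f^2$ is bounded and subharmonic on $\mathbb C$. It is therefore constant, which forces $f=0$. Uniqueness gives the symmetry and, with interior estimates, the continuity.

In the coordinate $z=e^w$, the function $\phi-2k\xi x$ is bounded near $z=0$, and its Laplacian is $O(|z|^{c-2})$, which is in $L^p$ for some $p>1$. The singularity is thus removable and the function is H\"older continuous. Interior gradient estimates in $w$ then give \eqref{ap}.

In a flat coordinate, $\Delta|v|\ge8\sinh2|v|\ge16|v|$. Comparison with the supersolution $1-\log(1-|\omega-\omega_0|^2)$ shows that $|v|\le1$ at the centre $\omega_0$ of any unit disc. Given a disc of radius $R$, we may therefore compare $|v|$ with the Bessel function $I_0(4|\omega-\omega_0|)/I_0(4R-4)$ on the concentric disc of radius $R-1$. With the interior gradient estimate, this gives \eqref{dec}.
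\end{proof}

\begin{lemma}\label{jol}
The solution \eqref{jo} exists and is unique, and its limit has the form \eqref{cc}. The functions $D_\pm$ are entire in $\theta$ and continuous in $(\theta,k,m)$. They satisfy
\begin{gather}
\label{sy}\overline{D_\pm(\theta)}=D_\pm(\bar\theta),\qquad D_+(\theta)=D_-(-\theta),\\
\label{wr}e^{-\ti\pi\mu/2}D_-(\theta)D_+(\theta+\ti\pi)+e^{\ti\pi\mu/2}D_+(\theta)D_-(\theta+\ti\pi)=2.
\end{gather}
\end{lemma}

\begin{proof}
The vector $\Xi=e^\Omega\tilde F$ satisfies $d\Xi=\big((1+\sigma^x)\,d\Omega+O(e^{-c|\omega|})|d\omega|\big)\Xi$ for large $\omega$, by \eqref{dec}. Without the error term, the propagator in a direction where $\re\Omega$ does not increase fixes $\mathbf e_-$ and has norm one. Here
$$\re\Omega=2\cosh(\re\theta)\re(e^{\ti\im\theta}\omega).$$
On any ray with $|\arg\omega+\im\theta|<\pi/2$, a Volterra equation therefore gives a solution with $\Xi\to\mathbf e_-$. It is unique, since two decaying solutions of the traceless system \eqref{lin} have zero Wronskian. Construct it on the ray $\arg\omega=-\im\theta$. Any large point of the closed half-plane in \eqref{jo} is joined to this ray by a circular arc on which $\re\Omega$ is monotone and the error term has small integral. By Gr\"onwall's inequality, \eqref{jo} follows. One ray serves for all nearby $\theta$, so the Volterra series shows that $F$ is entire in $\theta$ and continuous in all parameters.

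By \eqref{ap}, $\partial_xF=O(e^{cx})F$ and $\partial_yF=(-\ti k\xi\sigma^z+O(e^{cx}))F$ as $x\to-\infty$. This gives \eqref{cc}, with locally uniform convergence.

The functions $\overline{F(\bar w,\bar\theta)}$ and $-\sigma^xF(\bar w,-\theta)$ satisfy \eqref{lin} and \eqref{jo}, so they equal $F(w,\theta)$. This is \eqref{sy}. Finally, $\sigma^zF(w,\theta+\ti\pi)$ also solves \eqref{lin}. Its Wronskian with $F(w,\theta)$ equals $\det(\mathbf e_-,\mathbf e_+)=2$, as is seen on the ray $\arg\omega=-\im\theta-\pi/2$. Evaluating it as $x\to-\infty$ gives \eqref{wr}.
\end{proof}

\subsection{Asymptotics}

\begin{lemma}\label{asl}
Let $\Sigma'$ be a closed horizontal substrip of $\Sigma$.
\begin{enumerate}
\item As $\re\theta\to+\infty$ or $-\infty$ in $\Sigma'$, the functions $D_\pm$ tend to positive constants, uniformly in $\im\theta$ and locally uniformly in $(k,m)$.
\item If $k=1/4$ and $m\to\infty$, then $D_\pm\to1$ uniformly on $\Sigma'$.
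\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{sy}, we may assume that $\re\theta\ge0$. We work on the ray $\omega=\rho e^{\ti\psi}$, $\rho>0$, where $\psi=-\xi\im\theta/(1+\xi)$. Then $\psi$ stays in a compact subset of $(-\pi\xi/2,\pi\xi/2)$, and $\delta=\psi+\im\theta$ in a compact subset of $(-\pi/2,\pi/2)$. Each point of the ray is the centre of a flat disc of radius $c\rho$. By \eqref{ap} and \eqref{cc}, as $\rho\to0$,
\begin{equation}\label{va}
v=-\mu\log\rho+v_0+O(\rho^c),\qquad \tilde F\to e^{\mu(\theta+\ti\psi)\sigma^z/2}\begin{pmatrix}D_-\\-D_+\end{pmatrix},
\end{equation}
where the error term in $v$ has gradient $O(\rho^{c-1})$. As $|\mu|<1$, this and \eqref{dec} give, on the whole ray,
\begin{equation}\label{vb}
|\nabla_\omega v|\le C/\rho,\qquad |e^{\pm2v}-1|\le C/\rho^2.
\end{equation}
The vector $\Phi=e^{-v\sigma^z/2}\tilde F$ satisfies
\begin{equation}\label{ph}
d\Phi=\left\{(e^\theta\sigma^x-\partial_\omega v\,\sigma^z)\,d\omega+e^{-\theta}\begin{pmatrix}0&e^{-2v}\\e^{2v}&0\end{pmatrix}d\bar\omega\right\}\Phi.
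\end{equation}

To prove (1), put $\lambda=e^{\re\theta}$, $t=\lambda\rho$ and $e^\Omega\Phi=\alpha\mathbf e_-+\beta\mathbf e_+$. Since $\sigma^z$ exchanges $\mathbf e_+$ and $\mathbf e_-$, \eqref{vb} and \eqref{ph} give, for $t\ge1$,
$$\frac{d\alpha}{dt}=O(t^{-2})\alpha+O(t^{-1})\beta,\qquad
\frac{d\beta}{dt}=2\frac{d\Omega}{dt}\beta+O(t^{-1})(|\alpha|+|\beta|),$$
with $\re (d\Omega/dt)\ge\cos\delta$. Let $M$ be the supremum of $|\alpha|+|\beta|$ on $[t,\infty)$. Integrating from infinity, we find first $|\beta|\le CM/t$ and then $|\alpha-1|\le CM/t$. Thus there is a $t_0$, independent of $\theta$, such that $M\le2$ and
\begin{equation}\label{far}
e^\Omega\Phi=\mathbf e_-+O(1/t),\qquad t\ge t_0,
\end{equation}
uniformly in $\theta$.

Next consider $H=(\lambda^\mu e^{v_0})^{-\sigma^z/2}\tilde F$ as a function of $t$. The diagonal coefficients of its differential equation are $\pm\ti\,\partial_\psi v/2t=O(\lambda^{-c}t^{c-1})$ for bounded $t$. By \eqref{va}, the off-diagonal ones are $e^{\ti\delta}t^{\mp\mu}(1+o(1))+O(\lambda^{-2\mp2\mu}t^{\pm\mu})$. Let $\lambda\to\infty$ along a sequence on which $\delta$, $k$ and $m$ converge. The coefficients then converge in $L^1(0,t_1)$, for every $t_1$, to those of
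$$H_1'=e^{\ti\delta}t^{-\mu}H_2,\qquad H_2'=e^{\ti\delta}t^{\mu}H_1.$$
By \eqref{far}, $H(t_0)$ is bounded. So subsequences of $H$ converge, uniformly on each $[0,t_1]$, to solutions of this system. Again by \eqref{far}, each limit satisfies $t^{\mu\sigma^z/2}H=e^{-z}(\mathbf e_-+O(1/t))$, where $z=e^{\ti\delta}t$. In terms of Macdonald functions, the only such solution is
$$t^{\mu\sigma^z/2}H=\sqrt{\frac{2z}\pi}\begin{pmatrix}K_{2k}(z)\\-K_{1-2k}(z)\end{pmatrix}.$$
Comparing its value at $t=0$ with \eqref{va}, we obtain
\begin{equation}\label{dl}
D_-\to\frac{\Gamma(2k)e^{v_0/2}}{2^{\mu/2}\sqrt\pi},\qquad D_+\to\frac{2^{\mu/2}\Gamma(1-2k)e^{-v_0/2}}{\sqrt\pi}.
\end{equation}
The constant $v_0$ is continuous in $(k,m)$ by Lemma \ref{pdl}, and the sequence was arbitrary. This proves (1).

For (2), let $\mu=0$. The constants below are independent of large $m$. The flat metric is proportional to $m$, so \eqref{dec} gives $|v|\le Ce^{-cm}$ on the line $x=-1$. The same holds for $x\le-1$, where $|v|$ is bounded and subharmonic. There, $\Delta_wv=O(m^2e^{-cm}e^{\xi x})$, so the proof of \eqref{ap} gives $|\nabla_wv|\le Ce^{-cm}e^{cx}$ for $x\le-2$, with a smaller $c$. On the rest of the ray, $\rho\ge cm$ and $|v|+|\nabla_\omega v|\le Ce^{-c\rho}$. As a curve in the $w$-plane, the ray is independent of $m$ and asymptotically horizontal. Hence both $\sup|v|$ and $\int(|v|+|\nabla_\omega v|)\,d\rho$ tend to zero on it. By \eqref{ph} and Gr\"onwall's inequality, $e^\Omega\Phi\to\mathbf e_-$ uniformly in $\rho$ and $\theta$. Now let $\rho\to0$.
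\end{proof}

\subsection{The zeros}

Near the edges of $\Sigma$, we use the reflection symmetry in the line $y=\pi$.

\begin{lemma}\label{hel}
Let $\theta=t-\ti h/2$. If $t$ is real, then
\begin{equation}\label{re}
e^{-\ti r\sinh (t)/2\mp\pi\ti k}D_\pm(\theta)\in\mathbb R.
\end{equation}
If $0<\im t<\pi/2$, then
\begin{equation}\label{he}
\re\left(e^{\ti(1+\mu)\im t-\ti\pi\mu/2}D_-(\theta)\overline{D_+(\theta)}\right)>0.
\end{equation}
\end{lemma}

\begin{proof}
On the line $y=\pi$, we have $\partial_y\phi=0$ and $P=e^{\ti h}p$, with $p$ real. The vector $Y(x)=e^{\ti h\sigma^z/4}F(x+\ti\pi,\theta)$ thus satisfies
$$Y_1'=(e^{t+\phi}+pe^{-t-\phi})Y_2,\qquad Y_2'=(pe^{t-\phi}+e^{-t+\phi})Y_1.$$
By \eqref{cc},
$$Y(-\infty)=\big(e^{\mu t/2+\pi\ti k}D_-(\theta),\,-e^{-\mu t/2-\pi\ti k}D_+(\theta)\big)^t.$$
For $x>0$, we have $Y=\tilde F$ and, by \eqref{om}, $\Omega=2\lambda(x)\cosh t-\ti r\sinh (t)/2$, where $\lambda(x)$ is real and tends to $+\infty$ with $x$. If $t$ is real, the system is real, and \eqref{jo} shows that $e^{-\ti r\sinh(t)/2}Y$ is real. This is \eqref{re}. If $0<\im t<\pi/2$, then $Y(+\infty)=0$ and
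$$\frac d{dx}\im\big(e^tY_1\overline{Y_2}\big)=e^\phi\sin(2\im t)\big(|Y_1|^2+|e^tY_2|^2\big)>0.$$
So $\im(e^tY_1\overline{Y_2})<0$ at $x=-\infty$. As $2\pi k=\pi(1-\mu)/2$, this is \eqref{he}.
\end{proof}

We can now prove Theorem \ref{odt}. By \eqref{he} and \eqref{sy}, the functions $D_\pm$ do not vanish at points of $\Sigma$ whose distance from an edge is less than $\pi/2$. By Lemma \ref{asl}(1) and the argument principle, their number of zeros in $|\im\theta|\le h/2-\pi/4$ is finite and locally constant in $(k,m)$. By Lemma \ref{asl}(2), it is zero. Thus $D_\pm$ have no zeros in $\Sigma$ and are positive on $\mathbb R$.

Let $U=\arg D_+$ and $f=D_-/D_+$, with arguments vanishing on $\mathbb R$. Both $U$ and $\arg f$ are odd in $\im\theta$ and tend to zero at infinity in closed substrips. This fixes the branch in \eqref{he}, which becomes
\begin{equation}\label{af}
\left|\arg f(t-\ti h/2)-\frac{\pi\mu}2+(1+\mu)\im t\right|<\frac\pi2,\qquad0<\im t<\frac\pi2.
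\end{equation}
In particular, $\arg f$ is bounded on $\Sigma$. We write \eqref{wr} as
\begin{equation}\label{wf}
\frac2{D_+(\theta)D_+(\theta+\ti\pi)}=e^{-\ti\pi\mu/2}f(\theta)+e^{\ti\pi\mu/2}f(\theta+\ti\pi)
\end{equation}
and consider
$$X(t)=\re\left(e^{\ti\pi\mu/2}f(t-\ti h/2+\ti\pi)\right),\qquad t\in\mathbb R.$$
Assume from now on that $k\le1/4$ or $\xi\le1$. We claim that the following are equivalent:
\begin{itemize}
\item[(a)] $X(t)>0$ for all real $t$;
\item[(b)] $|U(\theta)+U(\theta+\ti\pi)|\le\pi/2$ for $-h/2<\im\theta<h/2-\pi$;
\item[(c)] $D_+$ is adapted to \eqref{cs}, and the corresponding $n$ is a vacuum.
\end{itemize}

Assume (a). By conjugation, $|\arg f-\pi\mu/2|<\pi/2$ on the line $\im\theta=h/2-\pi$. By \eqref{af} and the maximum principle, the same holds throughout the strip in (b). Conjugating again, $|\arg f(\theta+\ti\pi)+\pi\mu/2|<\pi/2$ in that strip. So both terms on the right of \eqref{wf} have positive real part. Since $U(\theta)+U(\theta+\ti\pi)$ vanishes for $\im\theta=-\pi/2$, we obtain (b).

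Assume (b). Since $U$ is bounded on closed substrips, (b) shows that it is bounded near the lower edge, and hence on $\Sigma$. By \eqref{re}, $D_+$ is adapted, and (c) follows from \eqref{zu}.

Assume (c), and let $\theta=t-\ti h/2$ with $t$ real and not a jump of $n$. By \eqref{re}, the first term on the right of \eqref{wf} is purely imaginary. Taking real parts and using \eqref{zu},
$$X(t)=\frac{2\cos\pi s(t)}{|D_+(\theta)D_+(\theta+\ti\pi)|}.$$
By Lemma \ref{trl}, the numerator is positive, and near a jump $t_j$ it is comparable to $|t-t_j|$. So is the denominator, since the zeros are simple. By continuity, $X(t_j)>0$ as well, which gives (a).

The set of $(k,m)$ under consideration is connected. Condition (a) is open, by Lemma \ref{asl}(1) and the inequality $\cos(\pi\mu/2)>0$. Condition (b) is closed. By Lemma \ref{asl}(2), (a) holds for $k=1/4$ and large $m$. Hence (c) always holds. Together with Proposition \ref{unp}, this proves Theorem \ref{odt}.

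\section{The supersymmetric case}\label{sus}

We finally return to $\eta=\pi/3$ and odd $N$, so that $\xi=2$, $k=1/4$ and $r=8m/3$. The appearance of Painlev\'e III in this case was found in \cite{fs,z}; see \cite{tw} for proofs on the level of integral equations and \cite{f} for the $Q$-functions. In our setting, it comes from a rotational symmetry.

Put $z=1+e^w$, so that $P\,dw^2=m^2z\,dz^2$. The function $\varphi=\phi-x$ solves
$$\partial_z\partial_{\bar z}\varphi=e^{2\varphi}-m^4|z|^2e^{-2\varphi}.$$
By \eqref{bc}, it is bounded near $z=1$, hence smooth there, and $\varphi-\frac12\log|z|$ is bounded at infinity. As in Lemma \ref{pdl}, such a solution is unique. Applying rotations and dilations, we conclude that
$$v=V(4|\omega'|),\qquad\omega'=\tfrac23\,mz^{3/2}=\omega+r/4,$$
where $V$ is independent of $m$. It is the solution of the Painlev\'e III equation
$$V''+\frac{V'}r=\frac12\sinh2V$$
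with $V=-\frac13\log r+O(1)$ at $0$ and $V\to0$ at infinity. In \eqref{va}, $v_0=V(r)$.

The following result confirms the limit equation that Bazhanov and Mangazeev \cite{bm} obtained formally from the non-stationary Lam\'e equation. The passage from a Lax pair to a Schr\"odinger equation follows an observation of Suleimanov \cite{s}.

\begin{theorem}
Let $\eta=\pi/3$, and let $N\to\infty$ through odd integers with $4Nq^{3/2}\to r$. Then
$$e^{-r(\cosh\theta-1)/2}\,\frac{D_N(\theta)}{D_N(0)}\to\frac{\mathcal Q(\theta,r)}{\mathcal Q(0,r)}$$
locally uniformly in $\Sigma$, where $\mathcal Q$ is entire in $\theta$ and satisfies
\begin{equation}\label{ma}
r\,\frac{\partial\mathcal Q}{\partial r}=\frac{\partial^2\mathcal Q}{\partial\theta^2}-\frac{r^2}4\sinh^2\theta\;\mathcal Q.
\end{equation}
Moreover,
$$\lim_{\theta\to\pm\infty}e^{r\cosh(\theta)/2}\mathcal Q(\theta,r)=e^{\mp V(r)/2}\tau(r),$$
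where
$$\tau(r)=\exp\left(-\frac14\int_r^\infty t\big(V'(t)^2-\sinh^2V(t)\big)\,dt\right).$$
\end{theorem}

\begin{proof}
The solution $e^{-r\cosh(\theta)/2}\tilde F$ is normalized as in \eqref{jo}, with $\omega'$ in place of $\omega$. As a function of $(\omega',\theta)$, it is therefore independent of $m$. By rotational symmetry, it depends only on $4|\omega'|$ and $\theta+\ti\arg\omega'$. By \eqref{va}, its value at $\omega'=r/4$ is
$$\mathcal F(\theta,r)=e^{-r\cosh(\theta)/2}\big(D_-(\theta),-D_+(\theta)\big)^t.$$
The radial and angular parts of the linear system now read $\partial_r\mathcal F=\mathcal A\mathcal F$ and $\partial_\theta\mathcal F=\mathcal B\mathcal F$, with
\begin{align*}
\mathcal A&=\frac12\begin{pmatrix}0&\cosh(\theta+V)\\ \cosh(\theta-V)&0\end{pmatrix},\\
\mathcal B&=\frac r2\begin{pmatrix}-V'&\sinh(\theta+V)\\ \sinh(\theta-V)&V'\end{pmatrix}.
\end{align*}
Since $\partial_\theta\mathcal B=r\mathcal A$ and $\mathcal B^2$ is scalar,
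$$\partial_\theta^2\mathcal F=r\,\partial_r\mathcal F+\frac{r^2}4\big(\sinh^2\theta+V'^2-\sinh^2V\big)\mathcal F.$$
Thus $\mathcal Q=\tau(r)e^{-r\cosh(\theta)/2}D_+(\theta)$ solves \eqref{ma}. The convergence is Corollary \ref{mc}, and the limits as $\theta\to\pm\infty$ follow from \eqref{dl} and \eqref{sy}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{a} A. Avila, \emph{Convergence of an exact quantization scheme}, Comm. Math. Phys. 249 (2004), 305--318.

\bibitem{bw} R. Bauerschmidt and C. Webb, \emph{The Coleman correspondence at the free fermion point}, J. Eur. Math. Soc. 26 (2024).

\bibitem{b} R. J. Baxter, \emph{Exactly Solved Models in Statistical Mechanics}, Academic Press, 1982.

\bibitem{blz} V. V. Bazhanov, S. L. Lukyanov and A. B. Zamolodchikov, \emph{Spectral determinants for Schr\"odinger equation and $Q$-operators of conformal field theory}, J. Stat. Phys. 102 (2001), 567--576.

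\bibitem{bm} V. V. Bazhanov and V. V. Mangazeev, \emph{Eight-vertex model and non-stationary Lam\'e equation}, J. Phys. A 38 (2005), L145--L153.

\bibitem{bmr} N. Berestycki, S. Mason and L. Rey, \emph{Massive holomorphicity of near-critical dimers and sine-Gordon model}, arXiv:2603.06498.

\bibitem{dv} C. Destri and H. J. de Vega, \emph{Unified approach to thermodynamic Bethe ansatz and finite size corrections for lattice models and field theories}, Nucl. Phys. B 438 (1995), 413--454.

\bibitem{dt} P. Dorey and R. Tateo, \emph{Anharmonic oscillators, the thermodynamic Bethe ansatz and nonlinear integral equations}, J. Phys. A 32 (1999), L419--L425.

\bibitem{dkkmt} H. Duminil-Copin, K. K. Kozlowski, D. Krachun, I. Manolescu and T. Tikhonovskaia, \emph{On the six-vertex model's free energy}, Comm. Math. Phys. 395 (2022), 1383--1430.

\bibitem{dklm} H. Duminil-Copin, K. K. Kozlowski, P. Lammers and I. Manolescu, \emph{Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$}, arXiv:2603.06268.

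\bibitem{f} P. Fendley, \emph{Airy functions in the thermodynamic Bethe ansatz}, Lett. Math. Phys. 49 (1999), 229--233.

\bibitem{fs} P. Fendley and H. Saleur, \emph{$N=2$ supersymmetry, Painlev\'e III and exact scaling functions in 2D polymers}, Nucl. Phys. B 388 (1992), 609--626.

\bibitem{fr} D. Fioravanti and M. Rossi, \emph{From finite geometry exact quantities to (elliptic) scattering amplitudes for spin chains: the 1/2-XYZ}, arXiv:hep-th/0504122.

\bibitem{gt} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem{kbp} A. Kl\"umper, M. T. Batchelor and P. A. Pearce, \emph{Central charges of the 6- and 19-vertex models with twisted boundary conditions}, J. Phys. A 24 (1991), 3111--3133.

\bibitem{k} K. K. Kozlowski, \emph{On condensation properties of Bethe roots associated with the XXZ chain}, Comm. Math. Phys. 357 (2018), 1009--1069.

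\bibitem{lz} S. L. Lukyanov and A. B. Zamolodchikov, \emph{Quantum sine(h)-Gordon model and classical integrable equations}, JHEP 07 (2010), 008.

\bibitem{l} A. Luther, \emph{Eigenvalue spectrum of interacting massive fermions in one dimension}, Phys. Rev. B 14 (1976), 2153--2159.

\bibitem{r} H. Rosengren, \emph{Special polynomials related to the supersymmetric eight-vertex model. II. Schr\"odinger equation}, arXiv:1312.5879.

\bibitem{s} B. I. Suleimanov, \emph{The Hamilton property of Painlev\'e equations and the method of isomonodromic deformations}, Differential Equations 30 (1994), 726--732.

\bibitem{tw} C. A. Tracy and H. Widom, \emph{Proofs of two conjectures related to the thermodynamic Bethe ansatz}, Comm. Math. Phys. 179 (1996), 667--680.

\bibitem{ww} E. T. Whittaker and G. N. Watson, \emph{A Course of Modern Analysis}, 4th ed., Cambridge University Press, 1927.

\bibitem{yy} C. N. Yang and C. P. Yang, \emph{One-dimensional chain of anisotropic spin-spin interactions. I}, Phys. Rev. 150 (1966), 321--327.

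\bibitem{z} Al. B. Zamolodchikov, \emph{Painlev\'e III and 2D polymers}, Nucl. Phys. B 432 (1994), 427--456.

\end{thebibliography}

\end{document}
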